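\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\keywords{Muskat problem, surface tension, self-similar solutions, non-uniqueness}
\subjclass[2020]{35R35, 35Q35, 35A02, 35C06, 76D27}

\begin{document}

\title{Non-uniqueness for the three-dimensional Muskat problem with surface tension}
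\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional one-phase Muskat problem with surface
tension has infinitely many classical solutions whose initial interface is
the Lipschitz graph of $-M|y|$, for every sufficiently large $M$. The
solutions are embedded surfaces of revolution with finite dissipation, and no
external force is applied. One of them is self-similar, and the others lie on
its unstable manifold. The proof combines a degree argument for a relaxed
profile problem, a sharp dissipation bound for slender cones, and a
Phragm\'en--Lindel\"of argument that turns the local Rayleigh--Plateau
instability of the profile into an eigenvalue of the non-self-adjoint
linearized operator.
\end{abstract}

\maketitle

\section{Introduction}

We study a viscous fluid that moves through a porous medium under the action of
surface tension alone. Surface tension is expected to round off a sharp point
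of the free boundary at once. Our purpose is to show that in three dimensions
it can do so in infinitely many ways.

Let $\Omega_t\subset\R^3$ be the fluid region and $\Gamma_t$ its boundary. We
write $n$ for the outer unit normal, $V$ for the normal velocity, and $H$ for the
sum of the principal curvatures, which is positive on a ball. With all physical
constants set to one, Darcy's law, incompressibility and the Young--Laplace law
give the one-phase Muskat, or Hele-Shaw, problem
\begin{equation}\label{Muskat}
 \Delta p=0\quad\text{in }\Omega_t,\qquad
 p=H,\quad V=-\partial_np\quad\text{on }\Gamma_t .
\end{equation}
The pressure is the finite-energy solution, that is,
$p\in\dot H^1(\Omega_t):=\{p\in L^6:\nabla p\in L^2\}$.

\subsection{Formulation and self-similar scaling}

Points are denoted by $X=(x,y)\in\R\times\R^2$, where $x$ is the depth, and
$r=|y|$. If the fluid lies below a graph $-x=\eta(t,y)$, then \eqref{Muskat} is the
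third-order equation $\partial_t\eta=-G(\eta)\kappa(\eta)$ of \cite{Nguyen,WY}. We
keep the geometric form because our interfaces overturn. A \emph{classical
solution} is a family of properly embedded surfaces, locally $C^1$ in time and
$C^4$ in space, that satisfies \eqref{Muskat} for $t>0$.

The problem is invariant under $\Omega_t\mapsto\lambda^{-1}\Omega_{\lambda^3t}$. Hence
the Lipschitz norm is critical, and cones are scale-invariant data. We consider
\[
 \mathcal C_\eps=\{r<\eps x\},\qquad\text{that is,}\qquad \eta_0(y)=-\eps^{-1}|y| .
\]
Thus small $\eps$ means a steep graph. For $\nu>0$, the family
$\Omega_t=(3\nu t)^{1/3}\Omega$ solves \eqref{Muskat} if and only if the profile
$\Omega$, with boundary $\Gamma$, satisfies
\begin{equation}\label{Profile}
 \Delta p=0\quad\text{in }\Omega,\qquad
 p=H,\quad \partial_np=-\nu X\cdot n\quad\text{on }\Gamma .
\end{equation}

\subsection{Related work and the main result}

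Problem \eqref{Muskat} is locally well posed for smooth data \cite{ES} and for
graphs in all subcritical Sobolev spaces \cite{Nguyen}. For the two-phase problem
with surface tension, Chen, Hu and Nguyen \cite{CHN} proved well-posedness at the
critical level, including global existence and uniqueness for planar interfaces
of small slope and equal viscosities.

Self-similar solutions of the gravity-driven problem were constructed from corners
and cones of small slope by Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen and Pausader
\cite{GGNP} and by Na \cite{Na}. With surface tension, planar wedges were studied
numerically in \cite{GMV}, and Agrawal and Patel \cite{AP} proved existence for
angles close to $\pi$. The closest work to ours is that of Wan and Yang \cite{WY}.
They constructed self-similar solutions of \eqref{Muskat} from circular cones of
small slope, by a contraction around the linear evolution.

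These results leave open whether a large cone determines its own evolution. Jia
and \v Sver\'ak \cite{JS1,JS2} observed, for the Navier--Stokes equations, that a
linearly unstable self-similar solution destroys uniqueness. Their program has
been carried out with an external force in \cite{ABC} and for supercritical heat
equations in \cite{GHLL}. For mean curvature flow, non-uniqueness occurs for double
cones \cite{AIC}, but the comparison principle excludes it for Lipschitz graphs.
For surface diffusion, Nichols and Mullins \cite{NM} found numerically that slender
tips shed drops, and Lamstaes and Eggers \cite{LE} computed strongly oscillating
self-similar profiles for slender cones.

We carry out the Jia--\v Sver\'ak program for \eqref{Muskat}, without forcing and
without computer assistance. To our knowledge, this is the first example of
non-uniqueness of classical solutions of the Muskat problem with surface tension.

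\begin{theorem}[Non-uniqueness from steep cones]\label{t:Main}
Let $k\geq7$ be an odd integer. There exist $\eps_k,c_k>0$ such that, for every
$0<\eps\leq\eps_k$, there are $a_0>0$ and a family of classical solutions
$(\Omega^a_t)_{0<t\leq1}$, $|a|\leq a_0$, of \eqref{Muskat} with the following
properties.
\begin{enumerate}
\item[(i)] The solution $\Omega^0_t=t^{1/3}\Omega^0_1$ is self-similar. The surface
$\Gamma_1^0$ is a smooth surface of revolution diffeomorphic to $\R^2$. Outside a
compact set it is given by $r=\eps x+O(x^{-k})$, and the first $k$ derivatives of
the error obey the same bound.
\item[(ii)] Each $\Gamma^a_t$ is a surface of revolution. It is the normal graph over
$\Gamma^0_t$ of a function whose $H^k$ norm is at most $C_\eps t^{\alpha}$, where
$\alpha\geq c_k\eps^{-2}$.
\item[(iii)] All the solutions have the initial datum $\mathcal C_\eps$. As
$t\downarrow0$, the Hausdorff distance between $\Gamma^a_t$ and
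$\partial\mathcal C_\eps$ is $O(t^{1/3})$, and the surfaces converge in
$C^{k-2}_{\mathrm{loc}}$ away from the vertex. Moreover,
$\int_0^1\int_{\Omega^a_t}|\nabla p|^2\,dX\,dt<\infty$.
\item[(iv)] If $a\neq a'$, then $\Gamma^a_t\neq\Gamma^{a'}_t$ along a sequence
$t\downarrow0$.
\end{enumerate}
\end{theorem}

\begin{remark}[Nature of the non-uniqueness]
The initial fluid region is convex and is smooth except at one point. The
solutions have the same topology, the same symmetry and the same asymptotic cone.
They also obey the same scale-invariant curvature bound $C_\eps t^{-1/3}$. By (ii),
they agree at $t=0$ to an order that tends to infinity with the slope. None of these
properties can therefore select a solution.
\end{remark}

\begin{remark}[Scope of the result]
The self-similar interface is a graph over its axis, but not over the horizontal
plane; see Remark~\ref{r:overturn}. The theorem thus concerns embedded interfaces
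issuing from a graph, and says nothing about uniqueness among solutions that remain
graphs. We do not determine the slope at which uniqueness first fails, and we do not
treat bounded drops or planar flows.
\end{remark}

\subsection{Main difficulties and strategy of the proof}

There is no explicit approximation of the profile, and no comparison principle. We
obtain the profile from the Leray--Schauder degree, as in \cite{JS1}. To keep it
embedded along the homotopy, we relax the curvature equation so that the meridian
may become vertical but cannot turn back. The relaxation preserves the energy
identity. With the normalization $\nu=\eps^2/3$, that identity and a formula for the
flux through cross-sections give
\[
 \int_\Omega|\nabla p|^2\leq C\eps .
\]
So the profile has nearly constant mean curvature at unit scale. A maximum principle
then gives $p>0$ wherever the meridian could be vertical, and the relaxation turns out
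to be inactive.

The second difficulty is spectral. At its smallest scale, the profile is close to a
cylinder, an unduloid or a catenoid, and each of these is unstable. However, the
linearized operator contains an unbounded drift and is not self-adjoint. For such
operators, local instability may produce only transient growth. We compare the
operator with a symmetrizable one, up to an error $\delta=\eps^{1/2}$ in the relevant
region. The number $N$ of modes that can grow is at most a power of $1/\eps$. If there
were no unstable eigenvalue, a determinant estimate would bound the resolvent by
$C^N$. The Phragm\'en--Lindel\"of principle would improve this to $C\delta^{-1/2}$,
contradicting the existence of a quasimode with error $\delta$. This step is an
analogue of Kahan's theorem \cite{Kahan} that a perturbation of size $\delta$ moves the
eigenvalues of a Hermitian $N\times N$ matrix by $O(\delta\log N)$.

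Section~\ref{s:relaxed} solves the relaxed problem. Section~\ref{s:profile} removes the
relaxation and describes the profile. Section~\ref{s:linear} produces the unstable
eigenvalue, and Section~\ref{s:nonlinear} constructs the remaining solutions.

\section{The relaxed profile problem}\label{s:relaxed}

From now on $\eps$ is small, and
\[
 \nu=\eps^2/3,\qquad \beta=\arctan\eps,\qquad \xi=\eps x,\qquad h_0=\max\{\xi,0\}.
\]
Unless stated otherwise, the constants $c,C>0$ do not depend on $\eps$ or on the
truncation introduced below, although they may depend on $k$. The symbol $o(1)$ denotes
a quantity that tends to zero with $\eps$, uniformly in the other variables.

\subsection{The truncated problem and its integral identities}

For $u\in\R$, set
\[
 \omega=\omega(u)=\min\{\max\{u,0\},\pi\},\qquad
 \varsigma(u)=\int_0^u\cos\omega(u')\,du' .
\]
Then $\varsigma=\sin u$ on $[0,\pi]$ and $\varsigma<0$ elsewhere. In particular,
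$\varsigma\leq\sin\omega$ and $\varsigma\sin\omega=\sin^2\omega$. We look for a meridian
$(x(s),r(s))$, parametrized by arclength from its tip $(x_0,0)$, such that $r>0$ for
$s>0$ and
\begin{equation}\label{relaxed}
 x'=\sin\omega,\qquad r'=\cos\omega,\qquad u'+\frac{\varsigma(u)}r=p,\qquad u(0)=0 .
\end{equation}
Where $0<u<\pi$, the last equation says that $H=p$. In all cases it implies
\begin{equation}\label{twoforms}
 (r\varsigma)'=rr'p,\qquad (\cos\omega)'=\Bigl(\frac{\sin\omega}r-p\Bigr)x' .
\end{equation}
A $C^1$ curve with $x'\geq0$ and unit speed is simple. Let $h(x)$ be the least value of
$r$ on the curve at abscissa $x$, with $h=0$ for $x\leq x_0$. The fluid region is
$\Omega=\{r<h(x)\}$, its cross-sections are the discs $\Omega(x)$, and
$n=(-\cos\omega,\sin\omega)$ in the $(x,r)$ plane.

The \emph{truncated problem} has parameters $\ell>0$ and $\theta\in[0,1]$. The curve
\eqref{relaxed} is required to end at $(\ell,\eps\ell)$, and it is continued by the ray
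$r=\eps x$. The resulting domain is Lipschitz. The pressure $p\in\dot H^1(\Omega)$ is the
weak solution of
\begin{equation}\label{Neumann}
 \Delta p=0\quad\text{in }\Omega,\qquad \partial_np=-\theta\nu X\cdot n\quad\text{on }\Gamma .
\end{equation}
The Neumann datum is bounded and vanishes on the ray. By the De Giorgi--Moser theory,
$p$ is H\"older continuous up to the boundary, with local bounds that depend only on the
Lipschitz character, the datum and the local $H^1$ norm; see \cite{Nittka}. The function
\begin{equation}\label{q}
 q=p+\tfrac12\theta\nu|X|^2\qquad\text{satisfies}\qquad
 \Delta q=\theta\eps^2,\qquad\partial_nq=0 .
\end{equation}
Hence the supremum of $q$ to the left of a cross-section is its supremum on that
cross-section.

Let $\bar p(x)$ be the mean of $p$ on $\Omega(x)$, let $p_\Gamma(x)$ be its boundary value,
and set
\[
 g^2=\int_{\Omega(x)}|\nabla p|^2dy,\qquad D=\int_\R g^2dx,\qquad
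 v=\int_{-\infty}^xh^2,\qquad j=\tfrac13xh^2-v .
\]
We write $|\Gamma^\ell|$ for the area swept by the curve \eqref{relaxed}, and
$|\Gamma_0^\ell|$ for the area of $\partial\mathcal C_\eps\cap\{x<\ell\}$. The first lemma
records the balance of energy, mass and axial force. The force balance is a version of
the flux formula for surfaces of constant mean curvature \cite{KKS}.

\begin{lemma}[Integral identities]\label{l:identities}
Every solution of the truncated problem satisfies
\begin{gather}
 D\leq2\theta\nu\bigl(|\Gamma_0^\ell|-|\Gamma^\ell|\bigr),\label{energy}\\
 \theta\eps^2|j|\leq hg\quad\text{for a.e. }x,\label{flux}\\
 \theta\eps^2v\leq C\sqrt{hD}+C\theta\eps^2(|x|+h)h^2\quad\text{for }x>x_0.\label{neck}
\end{gather}
On $(x_0,\ell)$, the quantity $m=\cos\omega$ is a locally absolutely continuous function
of $x$, and almost everywhere
\begin{equation}\label{slope}
 m_x=\frac{\sin\omega}h-p_\Gamma,\qquad |p_\Gamma-\bar p|\leq g,\qquad
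 |m_x|+|\bar p|\leq\frac3h+\frac{2\sqrt{Dv}}{h^2}+g .
\end{equation}
\end{lemma}

\begin{proof}
We have $D=-\theta\nu\int_\Gamma p\,X\cdot n$ and $X\cdot n=rx'-xr'$. By \eqref{twoforms}
and an integration by parts,
\begin{align*}
 \int p\,(rx'-xr')\,r\,ds
 &=\int\bigl(r\sin^2\omega-r^2(\cos\omega)'-x(r\varsigma)'\bigr)ds\\
 &=2\int r\,ds-r\,(r\cos\omega+x\varsigma)\big|_{x=\ell,\,r=\eps\ell}.
\end{align*}
Since $\varsigma\leq\sin\omega$, the boundary term is at most
$\eps\ell\sqrt{\ell^2+\eps^2\ell^2}=|\Gamma_0^\ell|/\pi$. This proves \eqref{energy}.

The divergence theorem on the part of $\Omega$ to the left of $\Omega(x)$, applied to
$\nabla p$ and to $X$, gives $\int_{\Omega(x)}\partial_xp=-\pi\theta\eps^2j$. This implies
\eqref{flux}. Next, integrate $\partial_xp$ over the same region and use the first identity
in \eqref{twoforms}. Since $0<u<\pi$ for almost every value of $x$, we obtain
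\[
 2h\sin\omega=h^2\bar p+\phi,\qquad
 \phi:=\theta\eps^2\int_{-\infty}^xj,\qquad |\phi|\leq\sqrt{Dv}.
\]
The formula $p_\Gamma-\bar p=h^{-2}\int_0^hr^2\partial_rp\,dr$ gives $|p_\Gamma-\bar p|\leq g$.
The second identity in \eqref{twoforms} is the formula for $m_x$, and \eqref{slope} follows.

Finally, fix $x>x_0$ and $h=h(x)$. Test \eqref{q} with the function $\zeta$ that equals $1$
to the left of $\Omega(x)$ and equals $\min\{1,(2-|X-(x,0)|/h)_+\}$ to its right. Then
\[
 \pi\theta\eps^2v\leq\Bigl|\int_\Omega\nabla q\cdot\nabla\zeta\Bigr|
 \leq Ch^{1/2}\bigl(D^{1/2}+\theta\eps^2(|x|+h)h^{3/2}\bigr),
\]
which is \eqref{neck}.
\end{proof}

\subsection{Existence for the truncated problem}

An upper bound for $p$ forces the tip to enclose a definite volume.

\begin{lemma}[The initial arc]\label{l:tip}
Suppose that $p\leq P$, with $P>0$, on an arc starting at the tip. On this arc,
$\varsigma\leq Pr/2$ and $\omega\leq\pi/6$ until $r$ first reaches $1/P$. At every later
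point of the arc, either $r\geq1/P$ or $v\geq1/(2P^3)$.

Moreover, if $x_0<\ell$, then $p\geq0$ at some point of the curve with $x=x_0$.
\end{lemma}

\begin{proof}
As long as $r'\geq0$, the first identity in \eqref{twoforms} gives $\varsigma\leq Pr/2$. The
first assertion follows by continuity. When $r$ reaches $1/P$ we have $m\geq1/2$. Since
$m_x\geq-P$, the radius does not decrease while $x$ advances by a further $1/(2P)$. This
proves the second assertion. If $p<0$ at all points with $x=x_0$, then $r\varsigma$ becomes
negative and keeps decreasing. Hence $u<0$ and $x=x_0$ along the whole curve.
\end{proof}

We call the part of the curve before $r$ reaches $1/P$ the \emph{initial arc}. The next
lemma is used both for the degree argument and for the removal of the truncation.

\begin{lemma}[Compactness]\label{l:compact}
Fix $\eps,\theta_0,P>0$. Consider the solutions with $\theta\geq\theta_0$, $D\leq P$ and
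$x_0\geq-P$ for which there is $x_1\in[1/P,P]$, $x_1\leq\ell$, with the following properties:
\begin{itemize}
\item $\Gamma\cap\{x\leq x_1\}$ has area at most $P$, and $p\leq P$ on it;
\item $\xi/2\leq h\leq2\xi$ and $|h'|\leq1$ for $x>x_1$.
\end{itemize}
Uniformly in this family, the curve has bounded length in $\{x\leq x_1\}$, and there
$r\geq c\min\{s,1\}$ and $u$ is Lipschitz. On bounded sets, the domains are uniformly
Lipschitz and the pressures are bounded in a H\"older space.
\end{lemma}

\begin{proof}
The constants in this proof depend on $\eps,\theta_0,P$. Lemma~\ref{l:tip} and \eqref{neck}
give $r\geq c\min\{s,1\}$. The area bound then controls the length, and hence $r$ and $v$.
Outside the initial arc, \eqref{slope} shows that $m$ is uniformly H\"older continuous in
$x$, and therefore in $s$. These parts of the curves are thus precompact in $C^1$, and their
limits are simple. The initial arc generates a graph of slope at most $1$ over a disc, and the
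tangent turns by at most $3\pi/4$ at $x_1$. Hence the domains are uniformly Lipschitz.

Sobolev's inequality in $\Omega\cap\{x>x_1\}$ and Poincar\'e's inequality bound $p$ in
$H^1_{\mathrm{loc}}$, and so in a H\"older space. Integrating the first identity in
\eqref{twoforms} gives $|\varsigma|\leq Cr$. Then \eqref{relaxed} bounds $u'$.
\end{proof}

\begin{proposition}[Solvability of the truncated problem]\label{p:truncated}
For every $\ell>0$, the truncated problem with $\theta=1$ has a solution.
\end{proposition}

\begin{proof}
Here the constants depend on $\eps$ and $\ell$. In the Banach space of functions
$u\in C[0,1]$ with $u(0)=0$, let $\mathcal U$ be the open set on which
$\int_0^t\cos\omega(u)>0$ for all $t\in(0,1]$. Given $u\in\mathcal U$, put
$s_*=\eps\ell/\int_0^1\cos\omega(u)$ and regard $u$ as a function of $s=s_*t$. The first two
equations in \eqref{relaxed} then define a curve from the axis to $(\ell,\eps\ell)$. Let $p_u$
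solve \eqref{Neumann} with $\theta=1$ in the corresponding domain. Define
$\mathcal Tu=\tilde u$ by
\[
 \tilde u(s)=\int_0^s\exp\Bigl(-\int_{s'}^s\frac{\varsigma(u)}{u\,r}\Bigr)p_u(s')\,ds',
 \qquad\text{so that}\qquad \tilde u'+\frac{\varsigma(u)}{u\,r}\tilde u=p_u .
\]
The fixed points of $\theta\mathcal T$ are the solutions of the truncated problem, with
$p=\theta p_u$.

Nearby elements of $\mathcal U$ give curves that are close in $C^1$. Their domains differ by a
bi-Lipschitz map close to the identity. Thus $p_u$ is locally uniformly H\"older continuous and
depends continuously on $u$. The coefficient $\varsigma(u)/(ur)$ is positive and $O(1/s)$ near
$s=0$, and is bounded elsewhere. So $\tilde u$ is Lipschitz, with a locally uniform bound. It
follows that $\mathcal T$ is continuous and locally compact.

We claim that the fixed points for $0\leq\theta\leq1$ form a compact subset of $\mathcal U$. By
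\eqref{energy}, $|\Gamma^\ell|\leq C$ and $D\leq C\theta$. Sobolev's inequality and local
boundedness in the exact cone give $|p|\leq C\sqrt\theta$ on $\Omega(2\ell)$. Therefore
$p\leq q\leq C\sqrt\theta$ for $x\leq\ell$.

If $\theta\leq\theta_0$ and $\theta_0$ is small, the area bound and Lemma~\ref{l:tip} show that
the whole curve is an initial arc. The proof of Lemma~\ref{l:compact} then applies without using
\eqref{neck}. If $\theta\geq\theta_0$, the last assertion of Lemma~\ref{l:tip} and the bound for
$q$ give $x_0\geq-C$, and Lemma~\ref{l:compact} applies with $x_1=\ell$. This proves the claim.

Cover the set of fixed points by finitely many small balls. On the closure of their union,
$\mathcal T$ is compact, and no map $\theta\mathcal T$ has a fixed point on the boundary. The union
contains $0$. Hence the Leray--Schauder degree of $\mathrm{Id}-\mathcal T$ equals $1$.
\end{proof}

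\subsection{Estimates independent of the truncation}

We now take $\theta=1$ and let $\ell$ be large, depending on $\eps$. The following estimate is the
source of all the smallness in the paper.

\begin{lemma}[Dissipation bound]\label{l:dissipation}
We have
\begin{gather}
 D\leq C\eps,\qquad \Bigl|v-\frac{h_0^3}{3\eps}\Bigr|\leq\frac{C(1+h_0)}\eps,\label{Dbound}\\
 |h-h_0|\leq\frac{C(1+g_1)}{1+|\xi|},\qquad\text{where }\int_\R g_1^2\,dx\leq\frac C\eps .\label{hbound}
\end{gather}
If $1\leq\xi\leq\eps\ell/2$, the part of $\Gamma$ to the left of $\Omega(x)$ has area at most
$C\xi^2/\eps$.
\end{lemma}

\begin{proof}
On the curve, $ds\geq\cos\beta\,dx+\sin\beta\,dr$, with equality on the cone. Multiplying by $r$,
integrating and using \eqref{energy}, we find
\begin{equation}\label{calibration}
 D\leq4\pi\nu\int_\R(h_0-h)_+\,dx .
\end{equation}
Let $b=h^2-h_0^2$ and $z=\int_{-\infty}^xb$. Then $j=xb/3-z$, so $(z/x^3)'=3j/x^4$. Since $z$ is
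bounded,
\[
 z(x)=-3x^3\int_x^\infty j(x')\,x'^{-4}dx'\qquad(x>0).
\]
Let $x_*=K/\eps$, where $K\geq1$ will be an absolute constant, and let
$I=\int_{x_*}^\infty|j|x^{-2}dx<\infty$. Using Fubini's theorem and $b=3(j+z)/x$, we get
\begin{equation}\label{zb}
 |z|\leq3Ix\quad(x\geq x_*),\qquad \int_{x_*}^\infty\frac{|b|}x\,dx\leq8I .
\end{equation}
As $(h_0-h)_+\leq|b|/h_0$, inequality \eqref{calibration} gives $D\leq C\eps(K^2+I)$. On the other
hand, by \eqref{flux} and \eqref{zb},
\[
 I^2\leq\frac D{\eps^4}\int_{x_*}^\infty\frac{h^2}{x^4}\,dx
 \leq\frac D\eps\Bigl(\frac1K+\frac{8I}{K^3}\Bigr)\leq\frac{C(K^2+I)^2}{K^3},
\]
with $C$ independent of $K$. Fixing $K$ large, we obtain $I\leq C$. This proves \eqref{Dbound},
since $v$ is monotone.

For $\xi\geq K$, we have $|b|\leq3|j|/x+C\leq3hg/(\eps\xi)+C$, and we divide by $h+h_0$. For
$\xi\leq-K$, we have $|j|\geq|x|h^2/3$, so that $h\leq3g/(\eps|\xi|)$. Since $v(x_*)\leq C/\eps$,
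estimate \eqref{hbound} holds with $g_1=g/\eps+h\mathbf 1_{\{|\xi|\leq K\}}$.

For the area, use \eqref{Dbound} to choose $x_1\in[x,2x]$ at which $h$ is continuous and
$h(x_1)\leq C\xi$. Apply the inequality for $ds$ to the right of $x_1$, and subtract the result from
$|\Gamma^\ell|\leq|\Gamma_0^\ell|$. The area to the left of $x_1$ is then at most
\[
 2\pi\int_0^{x_1}h_0+2\pi\int_\R(h_0-h)_++\pi\eps h(x_1)^2\leq C\xi^2/\eps .\qedhere
\]
\end{proof}

Far enough along the axis, these integral bounds become pointwise. Set
\[
 \xi_1=\eps^{-3/10}.
\]

\begin{lemma}[The far region]\label{l:far}
For $\xi\geq\xi_1/2$, the meridian is a graph with $|h'|=o(1)$ and $|h-\xi|\leq\eps^{-1/7}$. For
$\xi_1\leq\xi\leq\eps\ell/2$,
\begin{equation}\label{pq}
 |p|\leq C(1+\eps\xi^2),\qquad \xi^2/7\leq q\leq\xi^2/5 .
\end{equation}
Moreover, $q\leq\xi_1^2/5$ for $\xi\leq\xi_1$, and $\eps x_0\geq-2\xi_1$.
\end{lemma}

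\begin{proof}
Let $\xi\geq\xi_1/2$ and $x\leq\ell$. By \eqref{Dbound}, $v\simeq\xi^3/\eps$. If $h\leq\xi$, then
\eqref{neck} gives $\eps\xi^3\leq C\sqrt{\eps\xi}+C\eps\xi h^2$. Since $\eps\xi_1^5\to\infty$, we
conclude that $h\geq c\xi$ in all cases. Hence \eqref{slope} gives
\[
 |m_x|+|\bar p|\leq C\xi^{-1/2}+g .
\]
Take an interval of length $d=\eps^{-1/7}$ in this region. The oscillation of $m$ on it is at most
$Cd\xi_1^{-1/2}+C\sqrt{d\eps}=o(1)$. By \eqref{hbound}, the first and last thirds of the interval
contain points where
\[
 |h-\xi|\leq C\xi_1^{-1}(\eps d)^{-1/2}=C\eps^{-9/70}=o(1)\,d .
\]
The tangent is somewhere parallel to the chord through these points. Thus $m=o(1)$ on the whole
interval, and the first assertion follows.

A slab of $\Omega$ of thickness $\xi$ is now uniformly Lipschitz at scale $\xi$. On it, the mean of
$p$ is bounded, $\|\nabla p\|_{L^2}\leq C$, and $|\partial_np|\leq C\eps\xi$. Local boundedness gives the
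first estimate in \eqref{pq}. The second follows because $\nu|X|^2/2=(1+o(1))\xi^2/6$. The remaining
assertions follow from the maximum principle for $q$ and the last part of Lemma~\ref{l:tip}.
\end{proof}

We can now let $\ell\to\infty$ with $\eps$ fixed. Lemma~\ref{l:compact} applies for every large $x_1$.
Along a subsequence, $x_0$ converges, $u$ and $p$ converge locally uniformly, and $\nabla p$ converges
weakly. We obtain an infinite curve satisfying \eqref{relaxed}, together with a pressure
$p\in\dot H^1(\Omega)$ satisfying \eqref{Neumann} with $\theta=1$. The estimates
\eqref{flux}--\eqref{slope} and Lemma~\ref{l:tip} hold for the limit, with the same proofs. The bounds of
Lemmas~\ref{l:dissipation} and~\ref{l:far} pass to the limit, and \eqref{hbound} follows as before from
\eqref{flux} and \eqref{Dbound}. We work with this limit from now on.

\section{The self-similar profile}\label{s:profile}

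\subsection{Positivity of the curvature}

We first bound the radius in the region not covered by Lemma~\ref{l:far}.

\begin{lemma}[Width of the profile]\label{l:width}
On the part of the curve where $\xi\leq2\xi_1$, we have $r\leq B:=C\eps^{-1/3}$.
\end{lemma}

\begin{proof}
Let $b$ be the maximum of $r$ on this part. We may assume that $b\geq8\xi_1$. By Lemma~\ref{l:far}, the
maximum is then attained at a point $x_1$ with $\eps x_1<\xi_1/2$, and $m(x_1)=0$. Put
\[
 \varkappa=1+|\eps x_1|,\qquad d=c\min\{b,\ b^2\varkappa^{-3/2},\ \eps^{-1}\}.
\]
Since $\sqrt{Dv}\leq C\varkappa^{3/2}$ on $[x_1,x_1+d]$, estimate \eqref{slope} and a continuity argument
give $|m|\leq1/2$ and $h\geq b/2$ there, provided that $c$ is small. By \eqref{hbound},
$b^2d\leq C\varkappa^{-2}\eps^{-1}$. For each of the three possible values of $d$, this implies
$b\leq C\eps^{-1/3}$.
\end{proof}

The next proposition shows that the relaxation is inactive.

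\begin{proposition}[Removal of the relaxation]\label{p:positive}
We have $p>0$ on $\Gamma\cap\{\xi\leq\xi_1\}$, and $0<u<\pi$ for all $s>0$. Consequently, $\Omega$ is a
smooth solution of \eqref{Profile}.
\end{proposition}

\begin{proof}
Suppose that $p(X_*)\leq0$ at a point of the meridian with $\xi\leq\xi_1$. Set $q_*=q(X_*)+1/(10B)$. Let
$\gamma$ be the maximal arc of the meridian that contains $X_*$ and on which $q<q_*$.

\emph{Step 1: the arc $\gamma$ is short and contains no bulge.} Within distance $6B$ of $X_*$, the function
$\nu|X|^2$ varies by at most $C(\eps\xi_1B+\eps^2B^2)$. This is $o(1)/B$, because
$\eps\xi_1B^2=C\eps^{1/30}$. Thus $p<1/(8B)$ on every subarc of $\gamma$ that contains $X_*$ and has length
$l\leq6B$. On such a subarc, \eqref{twoforms} gives
\[
 \frac l4\geq\int(r+B)\,p\,x'\,ds
 =\int\Bigl(\frac{r+B}r\sin^2\omega+\cos^2\omega\Bigr)ds-\bigl[(r+B)\cos\omega\bigr]\geq l-4B .
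\]
Hence $l\leq16B/3$, and so $\gamma$ itself has length less than $6B$. At a point of $\gamma$ where
$u=\pi/2$, we have $u'=p-1/r<0$. Therefore $\cos\omega$ can change sign only from negative to positive. It
follows that there is $\hat x$ such that
\[
 |x-\hat x|\leq6B,\qquad(x-\hat x)\cos\omega\geq0\qquad\text{on }\gamma .
\]

\emph{Step 2: a sublevel set of $q$.} Let $\mathcal O$ be the component of $\{q<q_*\}$ in the closed meridian
section of $\Omega$ that contains $\gamma$. By Lemma~\ref{l:far}, $\mathcal O\subset\{\xi\leq2\xi_1\}$. So
$\mathcal O$ is bounded and $r\leq B$ on it.

We claim that $\mathcal O$ meets the meridian only in $\gamma$. Otherwise, a simple path in $\mathcal O$,
running through the open section, joins $\gamma$ to a point of the meridian outside $\gamma$. This path and the
arc between its endpoints enclose a bounded region. On the rotated region, $q$ is subharmonic, it satisfies
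$\partial_nq=0$ on the part of the boundary in $\Gamma$, and it is less than $q_*$ on the rest. Hence $q<q_*$
on the whole arc. This contradicts the maximality of $\gamma$.

\emph{Step 3: a barrier.} Choose a smooth function $0\leq\chi_2\leq1$ that vanishes on $[-6,6]$ and equals $1$
outside $[-7,7]$. Choose also a smooth, bounded, even function $\chi_1\geq0$, nondecreasing on $[0,\infty)$,
with $\chi_1''\geq1+\sup|\chi_2''|$ on $[-7,7]$ and $\chi_1''\geq-1$ everywhere. Then
\[
 \psi=B^2\chi_1\Bigl(\frac{x-\hat x}B\Bigr)+r^2\chi_2\Bigl(\frac{x-\hat x}B\Bigr)
\]
satisfies $\Delta\psi\geq1$ and $0\leq\psi\leq CB^2$ on $\mathcal O$. By Step 1, $\partial_n\psi\leq0$ on
$\gamma$. Thus $q-\eps^2\psi$ is superharmonic, with nonnegative normal derivative on $\gamma$, while $q=q_*$ on
the relative boundary of $\mathcal O$. The weak minimum principle gives $q(X_*)\geq q_*-C\eps^2B^2$. This is
impossible for small $\eps$, since $\eps^2B^3=C\eps$. We have proved that $p>0$.

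By \eqref{twoforms}, $u>0$ just after the tip. For $\xi\geq\xi_1/2$, the angle $u$ is close to $\pi/2$. In the
remaining region, $u$ cannot return to $0$, because $u'=p>0$ at such a point. If $u$ reached $\pi$, then from
that point on $x$ would be constant and $u'=p+(u-\pi)/r>0$. The curve would descend to the axis, which is
excluded. Hence $0<u<\pi$ and $H=p$.

The surface is now locally $C^{1,1}$. Alternating the Schauder estimates for \eqref{Neumann} and for $H=p$ shows
that it is smooth.
\end{proof}

\subsection{Decay to the cone}

The function $p_0=1/(\eps|X|)$ is harmonic away from the origin. On $\partial\mathcal C_\eps$ it equals the mean
curvature and has zero normal derivative. Set $\tilde p=p-p_0$ and $\tilde h=h-\xi$.

\begin{lemma}[Decay]\label{l:decay}
Let $N\geq1$. If $\eps$ is small enough, depending on $N$, then $\tilde h$, $\tilde p$ and their derivatives of
order at most $N$ are bounded by $x^{-N}$ in the region $\xi\geq\eps^{-1/2}$.
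\end{lemma}

\begin{proof}
We work where $\xi\geq\eps^{-2/5}$, so that $(\eps\xi^3)^{-1}=o(1)$. Put
\[
 \tilde g^2=\int_{\Omega(x)}|\nabla\tilde p|^2dy,\qquad E(x)=\int_x^\infty\tilde g^2\leq C .
\]
On $\Gamma$, let $\Theta=\nu|X|^3-\eps^{-1}\simeq\eps^2x^3$. Let $F=m-\sin\beta$, which is a smooth function of
$\tilde h'$ that vanishes at $0$ and has derivative $1+o(1)$. The boundary conditions become
\begin{equation}\label{farBC}
 \partial_n\tilde p\,\frac{ds}{dx}=\frac{\Theta\,(x\tilde h'-\tilde h)}{|X|^3},\qquad
 \tilde p_\Gamma=-F_x+R,\qquad |R|\leq o(1)\frac{|\tilde h'|}\xi+C\frac{|\tilde h|}{\xi^2},
\end{equation}
where $R=\sin\omega/h-p_0$.

\emph{Step 1: the Neumann condition.} Let $J=\int_{\Omega(x)}\partial_x\tilde p$, and let
$\sigma=x/|X|-\cos\beta$ on $\Gamma$. Then $|J|\leq C\xi\tilde g$ and $|\sigma|\simeq\eps|\tilde h|/x$. The first
condition in \eqref{farBC} says that $J'=2\pi\Theta\sigma'$. Since $\sigma\to0$ at infinity,
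\[
 2\pi\sigma=\frac J\Theta-\int_x^\infty\frac{J\Theta'}{\Theta^2},\qquad\text{and so}\qquad
 \eps\xi|\tilde h|\leq C\tilde g+Cx^2\int_x^\infty\tilde g(x')\,x'^{-3}dx' .
\]
Hardy's inequality gives $\int_x^\infty(\eps\xi\tilde h)^2\leq CE(x)$.

\emph{Step 2: the Dirichlet condition.} Partition $[x,\infty)$ into intervals whose lengths are comparable to the
local value of $\xi$. Let $\|\cdot\|$ be the $L^2$ norm on one of them. Poincar\'e's inequality in the
corresponding slab, together with the radial estimate used in \eqref{slope}, shows that $\tilde p_\Gamma$ is
within $C\|\tilde g\|$ of a constant. We bound the constant by testing the second condition in \eqref{farBC}
against a bump function. This gives
\[
 \|\tilde p_\Gamma\|+\|\tilde h''\|\leq C\bigl(\|\tilde g\|+\xi^{-1}\|\tilde h'\|+\xi^{-2}\|\tilde h\|\bigr).
\]
Use $\|\tilde h'\|^2\leq C\|\tilde h\|\|\tilde h''\|+C\xi^{-2}\|\tilde h\|^2$ and $\xi^{-2}\leq\eps\xi$, and sum over
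the intervals. With Step 1, we obtain
\begin{equation}\label{tail}
 \int_x^\infty\bigl((\eps\xi\tilde h)^2+\eps\xi\,\tilde h'^2+\tilde h''^2+\tilde p_\Gamma^2\bigr)\leq CE(x).
\end{equation}

\emph{Step 3: a Caccioppoli inequality.} Let $\zeta(x')$ be compactly supported in $(x,\infty)$, with
$0\leq\zeta\leq1$ and $|\zeta'|\leq C/x'$. Put $\Xi=\zeta^2\Theta|X|^{-3}hx'$. Then $|\Xi|\leq C\eps\xi^2$, and
$|\Xi'|\leq o(1)\eps\xi$ because $h'=o(1)$. Testing $\Delta\tilde p=0$ with $\zeta^2\tilde p$ gives
\[
 \int_\Omega\zeta^2|\nabla\tilde p|^2\leq4\int_\Omega\zeta'^2\tilde p^2
 +4\pi\Bigl|\int\Xi\Bigl(-\tilde h'F_x+\tilde h'R-\frac{\tilde h\,\tilde p_\Gamma}{x'}\Bigr)dx'\Bigr| .
\]
Since $\int_{\Omega(x')}\tilde p^2\leq C\xi^2(\tilde p_\Gamma^2+\tilde g^2)$, the first term on the right is at most
$C\eps^2E(x)$. The product $\tilde h'F_x$ is the derivative of a function of $\tilde h'$ bounded by $\tilde h'^2$.
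After an integration by parts, the second term is therefore at most
\[
 \int_x^\infty\bigl(o(1)\,\eps\xi\,\tilde h'^2+C\eps|\tilde h\tilde h'|+C\eps^2\xi|\tilde h\,\tilde p_\Gamma|\bigr).
\]
By \eqref{tail} and $(\eps\xi^3)^{-1}=o(1)$, this is $o(1)E(x)$. Letting $\zeta$ increase to $1$ on $[2x,\infty)$,
we find
\[
 E(2x)\leq o(1)E(x).
\]

\emph{Step 4: conclusion.} For $\xi\geq\frac12\eps^{-1/2}$, we have $\xi\eps^{2/5}\geq cx^{1/15}$. Iterating Step 3,
we obtain $E(x)\leq x^{-N'}$ there, with $N'$ as large as we wish when $\eps$ is small. By \eqref{tail}, $\tilde h$
is correspondingly small in $C^{1,1/2}$ on unit intervals, and $\tilde p$ is small in $H^1$ on unit balls. Now apply
Schauder estimates on unit balls, alternating between the two conditions in \eqref{farBC}. Each round gains two
derivatives of $\tilde h$ and loses a fixed power of $x$. Finitely many rounds prove the lemma.
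\end{proof}

We apply this lemma with $N=k+20$.

\subsection{The profile at its smallest scale}

Let $A=\nabla n$ be the second fundamental form. Set
\[
 \rho=\frac1{\sup_\Gamma|A|},\qquad \Sigma=\rho^{-1}\Gamma,\qquad \nu_*=\nu\rho^3,\qquad \delta=\eps^{1/2}.
\]
The surface $\Sigma$ solves \eqref{Profile} with $\nu_*$ in place of $\nu$. From now on, $\Omega$, $p$, $A$ and
$q=p+\nu_*|X|^2/2$ refer to $\Sigma$, and $\xi=\eps\rho x$ is the old function in the new coordinates. On $\Sigma$ we
define
\[
 V=-\partial_np=\nu_*X\cdot n,\qquad Z=\nabla_\Sigma q,\qquad
 \cQ(w)=\int_\Sigma\bigl(|\nabla w|^2-|A|^2|w|^2\bigr).
\]

\begin{proposition}[Uniform geometry and local instability]\label{p:geometry}
The following statements hold for small $\eps$.
\begin{enumerate}
\item[(a)] $\eps^C\leq\rho\leq C$, and $\Sigma\cap\{\xi\leq4/\delta\}$ has area at most $\eps^{-C}$.
\item[(b)] At each point of $\Sigma$ there is a tangent unit ball contained in $\Omega$.
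\item[(c)] Together with their derivatives of order at most $k+10$, the tensor $A$ is bounded by $C$, and $V$ and
$\nabla Z$ are bounded by $C\delta$. In the same sense, $|A|\leq C\delta$ where $\xi\geq1/\delta$, and
$|Z|\leq C\delta$ where $\xi\leq4/\delta$.
\item[(d)] There is a rotation-invariant $w_0\in C_c^\infty(\Sigma)$ such that $\cQ(w_0)\leq-1$ and
\[
 \Bigl|\int_\Sigma w_0\Phi\Bigr|\leq C\|\nabla\Phi\|_{L^2(\Omega)}\qquad\text{for all }\Phi\in\dot H^1(\Omega).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We argue in the old coordinates. The principal curvatures are $\sin\omega/r$ and $p-\sin\omega/r$. By
\eqref{Dbound}, there is an absolute constant $K_1\geq1$ such that $h>0$ for $\xi\geq K_1$. The area of
$\Gamma\cap\{K_1\leq\xi\leq2K_1\}$ is
\[
 2\pi\int\frac h{\sin\omega}\,dx\geq\frac{2\pi\rho K_1}\eps ,
\]
and it is at most $C/\eps$. Hence $\rho\leq C$.

For $\xi\geq1/\delta$, Lemma~\ref{l:decay} gives $|A|\leq C\delta$. For $\xi\leq1/\delta$, Lemma~\ref{l:far} and
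Proposition~\ref{p:positive} give $|p|\leq P:=C/\eps$ on $\Gamma$. On the initial arc, $\sin\omega/r\leq P/2$. Beyond it,
Lemma~\ref{l:tip} and \eqref{neck} give $r\geq\eps^C$. Thus $\rho\geq\eps^C$, and the area bound follows from
Lemma~\ref{l:dissipation}.

(b) In the new coordinates, $|m_x|\leq1$ and $\sin\omega\leq r$. Consider the unit circle that is tangent to the meridian
from inside. Its center has $r\geq0$, and $m_x=-1$ on its upper half. Comparing slopes on each side of the point of
tangency shows that this upper half lies below the meridian. The ball with the same center is therefore contained in
$\Omega$.

(c) For $\xi\geq1/\delta$, use Lemma~\ref{l:decay}, the bound $\rho\leq C$, and the formula
$\nabla Z=\nabla_\Sigma^2p+\nu_*\mathrm{Id}-VA$. For $\xi\leq5/\delta$, we have
\[
 |\nu_*X|\leq C\delta,\qquad \|\nabla p\|_{L^2(\Omega)}^2=\rho D\leq C\delta^2 .
\]
By (b) and $|A|\leq1$, the boundary is uniformly $C^{1,1}$ with a uniform interior collar. Schauder estimates for the
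Neumann problem give $\nabla p=O(\delta)$ in $C^{1/2}$ in the collar. Then $H=p$ is bounded in $C^{1,1/2}$, and $\Sigma$ is
uniformly $C^{3,1/2}$. Repeating the argument proves (c).

(d) It suffices to construct $w_0$, with uniform constants, along a subsequence of any sequence $\eps\to0$. Choose base
points where $|A|=1$. They lie in $\{\xi\leq1/\delta\}$. By (c), a subsequence of the pointed surfaces converges smoothly to a
complete nonflat surface $\Sigma_\infty$ of constant mean curvature. It is not compact, because $\Sigma$ is connected and not
compact.

The base points stay at a bounded distance from the axis. Otherwise the meridians would converge to a circle, which is
incompatible with $x'\geq0$. Thus $\Sigma_\infty$ is a surface of revolution with $x'\geq0$. By Delaunay's classification, it
is a cylinder, an unduloid or a catenoid.

Each of these surfaces has a rotation-invariant Jacobi field that vanishes on two parallels. We may take $\cos(x/r)$, $n_x$,
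and $X\cdot n$ with the origin at the center of the neck, respectively. On a slightly larger band, the first Dirichlet
eigenfunction $w_1$ is invariant and satisfies $\cQ(w_1)<0$. Subtract from $w_1$ an invariant function with the same integral,
spread over a long and distant band so that its Dirichlet energy is arbitrarily small. After smoothing, we have an invariant
compactly supported function with mean zero and $\cQ<0$.

Transplant this function to $\Sigma$, correct its mean slightly, and normalize. The last inequality in (d) follows from the trace
and Poincar\'e inequalities in the collar over a fixed band containing the support.
\end{proof}

\begin{remark}[The profile overturns]\label{r:overturn}
For small $\eps$, the function $h$ is not monotone. Otherwise, along a sequence, $\Sigma_\infty$ would be the unit cylinder, and
$r\leq2$ between the tip and the base point. The limit based at the tip would then be a complete noncompact surface of revolution
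of constant mean curvature that meets the axis and has bounded radius. No such surface exists.
\end{remark}

\section{Analysis of the linearized operator}\label{s:linear}

We pass to the similarity variables
\begin{equation}\label{similarity}
 \Gamma_t=(3\nu_*t)^{1/3}\{X+w(\tau,X)n:X\in\Sigma\},\qquad \tau=\frac{\log t}{3\nu_*} .
\end{equation}
Let $p_w$ be the pressure in the domain $\Omega_w$ bounded by the normal graph. The vector
$\mathbf n_w=n-(\mathrm{Id}+wA)^{-1}\nabla w$ is normal to that graph, and $\mathbf n_w\cdot n=1$. Problem \eqref{Muskat} becomes
\begin{equation}\label{weq}
 \partial_\tau w=-\mathbf n_w\cdot\bigl(\nabla p_w(X+wn)+\nu_*(X+wn)\bigr).
\end{equation}
In the rest of the paper, $\Delta$, $\nabla$ and $\dv$ act intrinsically on functions and fields defined on $\Sigma$. Let $G$ be the
Dirichlet--Neumann operator of $\Omega$ for extensions in $\dot H^1$, and let $\cJ=-\Delta-|A|^2$. The first variation of $p_w$ is
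harmonic, with boundary value $\cJ w+Vw$. Moreover, $\partial_nq=0$ implies that $\nabla^2q(n,n)=3\nu_*-\dv Z$. The linearization of
\eqref{weq} is therefore
\[
 \cL w=\cS w-G(Vw)+\dv(wZ)-3\nu_*w,\qquad \cS:=-G\cJ .
\]

\subsection{Energy estimates}

All functions on $\Sigma$ are henceforth rotation invariant, and they may be complex valued. We write
$\|w\|_s=\|(1-\Delta)^{s/2}w\|_{L^2}$, and $\langle\cdot,\cdot\rangle$ denotes the $L^2$ pairing. If $\Phi$ is the harmonic extension of
$\varphi$, then $\langle G\varphi,\varphi\rangle=\int_\Omega|\nabla\Phi|^2$. By Proposition~\ref{p:geometry}(b) and (c), the trace and
extension theorems hold in the collar with uniform constants. Hence
\begin{equation}\label{DN}
 0\leq\langle G\varphi,\varphi\rangle\leq C\|\varphi\|_{1/2}^2,\qquad
 \|\varphi\|_{1/2}^2\leq C\langle G\varphi,\varphi\rangle+C\|\varphi\|_0^2 .
\end{equation}
Local elliptic estimates show that $G:H^s\to H^{s-1}$ is bounded for $1/2\leq s\leq k+2$. Differentiating the Dirichlet problem along a
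tangential field $Y$ with bounded derivatives shows that $[Y,G]$ has the same property. Since $\Delta$ is a sum of squares of such
fields, $[\Delta,G]:H^s\to H^{s-2}$ is bounded for $3/2\leq s\leq k+2$.

Fix a cutoff $\chi=\chi(\xi)$ that equals $1$ for $\xi\leq2/\delta$ and vanishes for $\xi\geq3/\delta$. Let
$\mathcal K=\Sigma\cap\{\xi\leq2/\delta\}$ and
\[
 \mathcal D=\{w\in H^{5/2}:Z\cdot\nabla w\in H^{-1/2}\},\qquad
 (w,w')_\mu=\langle w,(\mu^2-\Delta)w'\rangle .
\]
The field $Z$ grows linearly. Integrations by parts involving $Z\cdot\nabla$ are justified by cutoffs $\zeta(X/R)$, because
$Z\cdot\nabla\zeta(X/R)$ is bounded and its support escapes to infinity.

\begin{lemma}[G\aa rding inequality]\label{l:Garding}
Let $\eta>0$. There are $\mu\in(0,1)$ and $c,C>0$, depending on $\eta$, such that for small $\eps$ and $w\in\mathcal D$,
\begin{equation}\label{Garding}
 \re(-\cL w,w)_\mu\geq c\|w\|_{5/2}^2-\eta\,(w,w)_\mu-C\|w\|_{L^2(\mathcal K)}^2 .
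\end{equation}
The same inequality holds for $\cS$ on $H^{5/2}$. In particular, if $\re\lambda\geq\eta$, then
\begin{equation}\label{localization}
 \|w\|_{5/2}\leq C\|(\lambda-\cL)w\|_{-1/2}+C\|\chi w\|_0 ,
\end{equation}
and likewise for $\cS$.
\end{lemma}

\begin{proof}
Let $\psi=(\mu^2-\Delta)w$. Then $\cJ w+Vw=\psi-W_1w-W_2w$, where $W_2$ is $|A|^2$ times a cutoff supported in $\mathcal K$ and equal to
$1$ for $\xi\leq1/\delta$. By Proposition~\ref{p:geometry}(c),
\[
 \|W_1\|_{C^1}\leq\mu^2+C\delta\leq2\mu^2,\qquad \|W_2\|_{C^1}\leq C .
\]
The terms $\dv(wZ)-3\nu_*w$ contribute at most $C\delta\|w\|_1^2$, since only derivatives of $Z$ remain after an integration by parts.
By the Cauchy--Schwarz inequality for $G$ and \eqref{DN},
\[
 \re(-\cL w,w)_\mu\geq\tfrac12\langle G\psi,\psi\rangle-C(\mu^4+\delta)\|w\|_1^2-C\|w\|_1\|w\|_{L^2(\mathcal K)} ,
\]
with $C$ independent of $\mu$. Since $\mu^2\|w\|_1^2\leq(w,w)_\mu$, we can choose first $\mu$ and then $\eps$ so that the last two
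terms cost at most $\frac\eta2(w,w)_\mu+C_\eta\|w\|_{L^2(\mathcal K)}^2$. Finally, \eqref{DN} and interpolation give
\[
 \langle G\psi,\psi\rangle+\eta\,(w,w)_\mu\geq c\|w\|_{5/2}^2 .
\]
This proves \eqref{Garding}, and \eqref{localization} follows. The proof for $\cS$ is the same.
\end{proof}

The last term in \eqref{Garding} involves only finitely many modes.

\begin{lemma}[Finite-rank reduction]\label{l:finite}
Let $\eta$ and $\mu$ be as above, and equip $H^1$ with $(\cdot,\cdot)_\mu$. We can write $\cL=\cL_0+\cF$, where $\cF$ has norm at most
$C$ on $H^1$ and rank $N\leq\eps^{-C}$, and where $\cL_0$ generates a strongly continuous semigroup with
$\|e^{\tau\cL_0}\|\leq e^{\eta\tau}$. For $\re\lambda\geq\eta$, the map $\lambda-\cL_0:\mathcal D\to H^{-1/2}$ is bijective, and its
inverse $\cR_0(\lambda)$ satisfies $\|\cR_0(\lambda)f\|_{5/2}\leq C\|f\|_{-1/2}$.

Moreover, for odd $i\leq k$, the equation $\partial_\tau w=\cL w+f$ with $w(\tau_0)\in H^i$ and $f\in L^2_\tau H^{i-3/2}$ has a unique
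solution in $C_\tau H^i\cap L^2_\tau H^{i+3/2}$ on bounded intervals. In a norm on $H^i$ equivalent to the usual one,
\begin{equation}\label{high}
 \frac d{d\tau}\|w\|_i^2+c\|w\|_{i+3/2}^2\leq C\|w\|_1^2+C\|f\|_{i-3/2}^2 .
\end{equation}
For large real $\lambda$, the resolvent $(\lambda-\cL)^{-1}$ maps $H^{i-3/2}$ into $H^{i+3/2}$.
\end{lemma}

\begin{proof}
Cover $\mathcal K$ by $N$ geodesic discs $O_l$ of a small fixed radius $r_0$, with bounded overlap. By Proposition~\ref{p:geometry},
$N\leq\eps^{-C}$. If $w_l$ is the mean of $w$ on $O_l$, then
\[
 \|w\|_{L^2(\mathcal K)}^2\leq Cr_0^2\|\nabla w\|_0^2+C\sum_l|O_l||w_l|^2 .
\]
Let $\cF$ be the self-adjoint operator on $H^1$ whose quadratic form is a large constant times the last sum. For small $r_0$,
\eqref{Garding} becomes
\begin{equation}\label{coercive}
 \re(-\cL_0w,w)_\mu\geq c\|w\|_{5/2}^2-\eta\,(w,w)_\mu .
\end{equation}

For the higher norms, let $\mathcal M=(1-\Delta)^{(i-1)/2}$. The commutator $[\Delta,Z\cdot\nabla]$ has bounded coefficients, since they
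involve only derivatives of $\nabla Z$. By the bound for $[\Delta,G]$, the operator $[\mathcal M,\cL]$ maps $H^{i+1/2}$ into $H^{-1/2}$.
Applying \eqref{Garding} to $\mathcal Mw$ and interpolating, we obtain
\[
 \re(-\mathcal M\cL w,\mathcal Mw)_\mu\geq c\|w\|_{i+3/2}^2-C\|w\|_1^2 .
\]

Replace $Z$ by $\zeta(X/R)Z$ in the transport term. The bounds on $\nabla Z$, and hence both inequalities, are uniform for large $R$. The
forms are now bounded, so the Lax--Milgram theorem and its parabolic version solve the stationary and evolution problems. Letting
$R\to\infty$ gives existence. The energy inequalities give uniqueness and the stated bounds. The semigroup is obtained from
\eqref{coercive} and the Lumer--Phillips theorem.
\end{proof}

\subsection{The unstable eigenvalue}

We first show that $\cL$ and $\cS$ almost agree after localization.

\begin{lemma}[Comparison]\label{l:compare}
For $w\in H^{5/2}$,
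\[
 \|\chi\cL w-\cS(\chi w)\|_{-1/2}+\|\cL(\chi w)-\chi\cS w\|_{-1/2}\leq C\delta\|w\|_{5/2}.
\]
\end{lemma}

\begin{proof}
The functions $V$ and $\nu_*$, the derivatives of $\chi$, and the field $Z$ on the support of $\chi$ are all $O(\delta)$, together with
their derivatives. So it suffices to bound $[G,\chi]$ from $H^{1/2}$ to $H^{-1/2}$. If $\Phi,\Psi$ are the harmonic extensions of
$\varphi,\psi$, then
\[
 \langle[G,\chi]\varphi,\psi\rangle=\int_\Omega\nabla\chi\cdot(\Phi\nabla\overline\Psi-\overline\Psi\nabla\Phi).
\]
On the support of $\nabla\chi$, the cross-sections are discs of radius $h\geq1$, and $h|\nabla\chi|\leq C\eps$. On such a disc,
\[
 \int|\Phi|^2\leq Ch^2\int|\nabla\Phi|^2+Ch\oint|\varphi|^2 .
\]
Thus $\|\Phi\nabla\chi\|_{L^2(\Omega)}\leq C\eps\|\varphi\|_{1/2}$, and the same holds for $\Psi$. The commutator has norm at most $C\eps$.
\end{proof}

The operator $\cS$ is a product of two symmetric operators, one of which is nonnegative. This gives the following two properties.

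\begin{lemma}[The operator $\cS$]\label{l:S}
\begin{enumerate}
\item[(a)] There are $\Lambda\in[c,C]$ and $w_1\in H^{5/2}$ such that $\|w_1\|_{5/2}=1$ and
$\|(\Lambda-\cS)w_1\|_{-1/2}\leq C\delta$.
\item[(b)] If $\Lambda/2\leq\re\lambda\leq2\Lambda$ and $0<|\im\lambda|\leq1$, then
\[
 \|w\|_{5/2}\leq\frac C{|\im\lambda|}\|(\lambda-\cS)w\|_{-1/2}\qquad\text{for all }w\in H^{5/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{DN}, $G+\delta:H^{1/2}\to H^{-1/2}$ is an isomorphism. Let $\mathcal H$ be $H^{-1/2}$ with the equivalent Hilbert norm
\[
 \|w\|_{\mathcal H}^2=\langle w,(G+\delta)^{-1}w\rangle
 =\sup_{\varphi\neq0}\frac{|\langle w,\varphi\rangle|^2}{\langle(G+\delta)\varphi,\varphi\rangle}.
\]
Taking $\varphi=w$ gives $\|w\|_0^2\leq C\|w\|_{\mathcal H}\|w\|_1$. Hence $\cQ$, with domain $H^1$, is a closed form on $\mathcal H$ and
is bounded below by $-C$. The associated self-adjoint operator is $(G+\delta)\cJ$, with domain $H^{5/2}$.

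Let $-\Lambda$ be the bottom of its spectrum. Then $\Lambda\leq C$. The function $w_0$ of Proposition~\ref{p:geometry}(d) satisfies
$\|w_0\|_{\mathcal H}\leq C$, so $\Lambda\geq c$. Let $w_1$ be a normalized approximate eigenvector at $-\Lambda$, with error at most
$\delta$ in $H^{-1/2}$. Since $\delta\cJ w_1=O(\delta)$, this proves (a).

(b) Let $f=(\lambda-\cS)w$ and $\varphi=\cJ w$. Then
\[
 \lambda\cQ(w)+\langle G\varphi,\varphi\rangle=\langle f,\varphi\rangle .
\]
The imaginary part bounds the real number $\cQ(w)$. It follows that
\[
 \langle G\varphi,\varphi\rangle\leq C|\im\lambda|^{-1}\|f\|_{-1/2}\|w\|_{5/2}.
\]
Since $\lambda w=f-G\varphi$, we also have
$\|w\|_{-1/2}\leq C\|f\|_{-1/2}+C\langle G\varphi,\varphi\rangle^{1/2}$. By \eqref{DN} and interpolation,
\[
 \|w\|_{5/2}^2\leq C\langle G\varphi,\varphi\rangle+C\|w\|_{-1/2}^2 .
\]
These three inequalities give (b).
\end{proof}

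We can now prove the spectral instability of the profile.

\begin{proposition}[Linear instability]\label{p:unstable}
For small $\eps$, the growth bound $\gamma_0$ of $e^{\tau\cL}$ on $H^1$ satisfies $\gamma_0\geq c$. There is an eigenvalue $\lambda_*$ of
$\cL$ with $\re\lambda_*=\gamma_0$, and it has an eigenfunction $w_*\in H^{k+3/2}$.
\end{proposition}

\begin{proof}
Fix $\eta>0$, independent of $\eps$, such that $\Lambda\geq4\eta$, and apply Lemma~\ref{l:finite}. Suppose that $\cL$ has no eigenvalue in
the half-plane $\re\lambda>\eta$. We estimate its resolvent $\cR(\lambda)$ as an operator from $H^{-1/2}$ to $H^{5/2}$.

\emph{Step 1: an exponential bound.} We have $\lambda-\cL=(\mathrm{Id}-\cF\cR_0(\lambda))(\lambda-\cL_0)$. Let $d(\lambda)$ be the
determinant of $\mathrm{Id}-\cF\cR_0(\lambda)$ restricted to the range of $\cF$. It is holomorphic in $\re\lambda>\eta$, it has no zeros
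there, and $|d|\leq C_1^N$. At $\lambda=\eta+1+2\|\cF\|$, we have $\|\cF\cR_0\|\leq1/2$ on $H^1$, and so $|d|\geq2^{-N}$.

Harnack's inequality for the nonnegative harmonic function $N\log C_1-\log|d|$ gives $|d|\geq C^{-N}$ on the rectangle
\[
 \Pi=\{|\re\lambda-\Lambda|\leq\Lambda/2,\ |\im\lambda|\leq\sqrt\delta\}.
\]
Every invertible $N\times N$ matrix $T$ satisfies $\|T^{-1}\|\leq\|T\|^{N-1}/|\det T|$. Hence $\cR$ is holomorphic near $\Pi$, and
\[
 \|\cR(\lambda)\|\leq C^{N+1}\qquad\text{on }\Pi .
\]

\emph{Step 2: the horizontal sides.} Let $\lambda\in\Pi$ with $|\im\lambda|=\sqrt\delta$, and let $w=\cR(\lambda)f$. By
Lemmas~\ref{l:compare} and~\ref{l:S}(b),
\[
 \|\chi w\|_{5/2}\leq C\delta^{-1/2}\bigl(\|f\|_{-1/2}+\delta\|w\|_{5/2}\bigr).
\]
Insert this in \eqref{localization} and absorb the last term. We obtain $\|\cR(\lambda)\|\leq C\delta^{-1/2}$.

\emph{Step 3: the Phragm\'en--Lindel\"of argument.} On $\Pi$, consider the holomorphic function
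\[
 \cR(\lambda)\exp\Bigl(-\cosh\frac{\lambda-\Lambda}{\sqrt\delta}\Bigr).
\]
The real part of the hyperbolic cosine is at least $\frac12\cosh((\re\lambda-\Lambda)/\sqrt\delta)$. On the horizontal sides, the function
is therefore bounded by $C\delta^{-1/2}$. On the vertical sides, it is bounded by
\[
 C^{N+1}\exp\bigl(-\tfrac12\cosh(c\eps^{-1/4})\bigr)\leq1,
\]
because $N\leq\eps^{-C}$. The maximum principle gives $\|\cR(\Lambda)\|\leq C\delta^{-1/2}$.

\emph{Step 4: the quasimode.} Let $w_1$ be given by Lemma~\ref{l:S}(a). Estimate \eqref{localization} for $\cS$ shows that
$\|\chi w_1\|_0\geq c$. By Lemma~\ref{l:compare}, $\|(\Lambda-\cL)(\chi w_1)\|_{-1/2}\leq C\delta$. Step 3 now yields $c\leq C\sqrt\delta$,
which is false for small $\eps$.

Thus $\cL$ has an eigenvalue with real part larger than $\eta$. A compact perturbation of a generator does not change the essential growth
bound \cite[Proposition~IV.2.12]{EN}. So the essential growth bound of $e^{\tau\cL}$ is at most $\eta<\gamma_0$. Whenever the growth bound
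exceeds the essential one, it is the real part of an eigenvalue \cite[Corollary~IV.2.11]{EN}. This gives $\lambda_*$ and $w_*$. Finally,
$w_*=(\lambda-\lambda_*)(\lambda-\cL)^{-1}w_*$ for large $\lambda$. Applying the last assertion of Lemma~\ref{l:finite} with
$i=1,3,\ldots,k$ shows that $w_*\in H^{k+3/2}$.
\end{proof}

\section{The nonlinear remainder and the fixed-point construction}\label{s:nonlinear}

We now fix $\eps$, and the constants may depend on it. The surface $\Sigma$ is smooth, embedded and asymptotic to a cone. It therefore has a
uniform tubular neighborhood, and the normal graph of a small function in $H^k$ is embedded. Lemma~\ref{l:decay} also gives
$\nabla p\in H^{k+1}(\Omega)$.

\subsection{The nonlinear remainder}

We write \eqref{weq} as $\partial_\tau w=\cL w+\cN(w)$, where $\cN(0)=0$.

\begin{lemma}[Quadratic estimate]\label{l:nonlinear}
If $w,w'\in H^{k+3/2}$ are real valued and small in $H^k$, then
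\begin{align*}
 \|\cN(w)-\cN(w')\|_{k-3/2}\leq{}&C\bigl(\|w\|_k+\|w'\|_k\bigr)\|w-w'\|_{k+3/2}\\
 &+C\bigl(\|w\|_{k+3/2}+\|w'\|_{k+3/2}\bigr)\|w-w'\|_k .
\end{align*}
\end{lemma}

\begin{proof}
Let $X^\top$ be the tangential part of $X$. The nonlinear part of the drift in \eqref{weq} is
\[
 -\nu_*w\,\nabla w\cdot(\mathrm{Id}+wA)^{-1}AX^\top .
\]
The field $\nu_*AX^\top=\nabla V$ has bounded derivatives. So this term satisfies the estimate, by the product rule in Sobolev spaces.

The mean curvature of the normal graph is $H+\cJ w+\cN_0(w)$. The remainder has the form
$\cN_0(w)=a_1(w,\nabla w):\nabla^2w+a_2(w,\nabla w)$, where $a_1$ vanishes at the origin and $a_2$ vanishes to second order. By the tame
product and composition estimates, $\cN_0$ satisfies the stated inequality with $\|\cdot\|_{k-1/2}$ on the left.

For the pressure, choose a bounded linear operator $\mathcal E:H^k\to H^{k+1/2}(\Omega)^3$ with $\mathcal Ew=wn$ on $\Sigma$. For small $w$,
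the map $\mathrm{id}+\mathcal Ew$ is a diffeomorphism from $\Omega$ onto $\Omega_w$. The harmonic function in $\Omega_w$ with boundary value
$H+\varphi$ pulls back to $p+\Phi$, where
\[
 \dv(\mathsf A_w\nabla\Phi)=-\dv\bigl((\mathsf A_w-\mathrm{Id})\nabla p\bigr)\quad\text{in }\Omega,\qquad \Phi=\varphi\quad\text{on }\Sigma .
\]
The matrix $\mathsf A_w-\mathrm{Id}$ vanishes at $w=0$ and depends smoothly on $w\in H^k$, with values in the algebra $H^{k-1}(\Omega)$. The
solution in $\dot H^1$ of $\Delta\Phi=\dv\mathbf f$ with boundary value $\varphi$ satisfies
\[
 \|\nabla\Phi\|_{H^{k-1}(\Omega)}\leq C\|\mathbf f\|_{H^{k-1}(\Omega)}+C\|\varphi\|_{k-1/2}.
\]
This follows from the Lax--Milgram theorem and the sum of the local elliptic estimates. A Neumann series and the trace theorem now show that
the pressure term in \eqref{weq} has the form
\[
 \mathcal P_0(w)+\mathcal P_1(w)\bigl(\cJ w+\cN_0(w)\bigr).
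\]
Here $\mathcal P_0$ and $\mathcal P_1$ are smooth on a small ball of $H^k$, with values in $H^{k-3/2}$ and in the bounded operators from
$H^{k-1/2}$ to $H^{k-3/2}$, respectively. The nonlinear part of this expression is
\[
 \bigl(\mathcal P_0(w)-\mathcal P_0(0)-D\mathcal P_0(0)w\bigr)+\bigl(\mathcal P_1(w)-\mathcal P_1(0)\bigr)\cJ w+\mathcal P_1(w)\cN_0(w).
\]
Each of these three terms obeys the required estimate.
\end{proof}

\subsection{Fixed-point formulation}

We follow the unstable manifold construction of \cite{JS2,ABC}. Let $\gamma=\frac32\gamma_0$. On the interval $(-\infty,0]$, let $\mathcal X$ be
the space of real-valued functions in $C_\tau H^k$ with finite norm
\[
 \|w\|_{\mathcal X}=\sup_{\tau\leq0}e^{-\gamma\tau}\|w(\tau)\|_k+\|e^{-\gamma\tau}w\|_{L^2_\tau H^{k+3/2}} .
\]
If $w_*$ is the eigenfunction of Proposition~\ref{p:unstable}, chosen real when $\lambda_*$ is real, we set
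$w_{\mathrm{lin}}(\tau)=\re(e^{\lambda_*\tau}w_*)$.

\begin{proposition}[The unstable manifold]\label{p:manifold}
There is $a_0>0$ such that, for $|a|\leq a_0$, equation \eqref{weq} has a solution on $(-\infty,0]$ of the form
\[
 w^a=a\,w_{\mathrm{lin}}+\tilde w^a,\qquad \|\tilde w^a\|_{\mathcal X}\leq Ca^2 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal Gf(\tau)=\int_{-\infty}^\tau e^{(\tau-\tau')\cL}f(\tau')\,d\tau'$. Since $\gamma>\gamma_0$, Young's inequality gives
\[
 \|e^{-\gamma\tau}\mathcal Gf\|_{L^2_\tau H^1}\leq C\|e^{-\gamma\tau}f\|_{L^2_\tau H^1}.
\]
Multiply \eqref{high}, with $i=k$, by $e^{-2\gamma\tau}$ and integrate. For $f$ compactly supported in time, and then by density, we obtain
\[
 \|\mathcal Gf\|_{\mathcal X}\leq C\|e^{-\gamma\tau}f\|_{L^2_\tau H^{k-3/2}} .
\]

Define $\Psi_a(\tilde w)=\mathcal G\cN(a\,w_{\mathrm{lin}}+\tilde w)$. We have
$\|w_{\mathrm{lin}}(\tau)\|_{k+3/2}\leq Ce^{\gamma_0\tau}$ and $2\gamma_0>\gamma$. On the ball $\|\tilde w\|_{\mathcal X}\leq|a|$,
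Lemma~\ref{l:nonlinear} therefore gives
\[
 \|\Psi_a(\tilde w)\|_{\mathcal X}\leq Ca^2,\qquad
 \|\Psi_a(\tilde w)-\Psi_a(\tilde w')\|_{\mathcal X}\leq C|a|\,\|\tilde w-\tilde w'\|_{\mathcal X}.
\]
For small $|a|$, the map $\Psi_a$ is a contraction of this ball. Its fixed point is $\tilde w^a$.
\end{proof}

It remains to return to the original variables.

\begin{proof}[Proof of Theorem~\ref{t:Main}]
Define $\Gamma^a_t$, for $0<t\leq1$, by \eqref{similarity} with $w=w^a$. Since $w^a\in C_\tau H^k$ and $k\geq7$, the right-hand side of
\eqref{weq} is continuous. We thus obtain embedded, rotation-invariant classical solutions of \eqref{Muskat}. For $a=0$ we have $w^a=0$, and
(i) follows from Proposition~\ref{p:positive} and Lemma~\ref{l:decay}.

In terms of $t$, we have
\[
 \|w^a(\tau)\|_k\leq Ce^{\gamma_0\tau}=Ct^{\gamma_0/(\eps^2\rho^3)} .
\]
The exponent is at least $c\eps^{-2}$, with $c$ independent of $\eps$, by Propositions~\ref{p:geometry}(a) and~\ref{p:unstable}. Undoing the
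dilation costs at most a factor $Ct^{-k/3}$. This proves (ii).

The convergence statements in (iii) follow from (i), (ii) and the Sobolev embedding. The energy $\int_{\Omega_w}|\nabla p_w|^2$ is bounded for
$w$ in a small ball of $H^k$. By scaling, the dissipation at time $t$ is $O(t^{-1/3})$, which is integrable.

Finally,
\[
 e^{-\gamma_0\tau}(w^a-w^{a'})=(a-a')\re\bigl(e^{i\tau\im\lambda_*}w_*\bigr)+O(e^{\gamma_0\tau/2})\qquad\text{in }H^k .
\]
If $a\neq a'$, the first term on the right is a nonzero periodic or constant function of $\tau$. Hence $w^a(\tau)\neq w^{a'}(\tau)$ along a
sequence $\tau\to-\infty$. Distinct small functions have distinct normal graphs, and (iv) follows.
\end{proof}

\end{document}
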